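\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Av}{A_{\mathrm{av}}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Keldysh formula for resonances in the AC Stark effect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ionization of a bound state by a linearly polarized oscillating electric field is studied for bounded, compactly supported potentials in three dimensions.
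The frequency and the field strength tend to zero with an arbitrary fixed ratio.
Away from multiphoton resonances with other bound states, the survival amplitude is shown to decay exponentially, uniformly in time, at the rate predicted by Keldysh and by Perelomov, Popov and Terent'ev.
Both the exponent and the prefactor are obtained.
Away from thresholds, the same formula gives the width of a Floquet resonance.
The main tool is an Agmon estimate in the photon number, which shows that the strong field approximation is asymptotically exact.
\end{abstract}

\section{Introduction}
The subject of this paper is the decay of a bound state under the AC Stark Hamiltonian
\[ P(t)=H+\beta\cos(\omega t)x_1,\qquad H=-\tfrac12\Delta+V(x), \]
acting on $L^2(\R^3)$. Here $\beta>0$ is the field strength and $\omega>0$ is the frequency.
The propagator of $P(t)$ is denoted by $U(t,t')$. We impose the following conditions on $H$:

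\begin{assumption}
The potential $V\in L^\infty(\R^3;\R)$ has compact support, and $Hu=0$ has no nonzero solution tending to zero at infinity.
The number $E_0=-\kappa^2/2$, $\kappa>0$, is a simple eigenvalue of $H$ with a real normalized eigenfunction $\psi$.
The origin is chosen so that $\int x_1\psi^2dx=0$, and the limits
\[ C_\pm=\lim_{r\to\infty}re^{\kappa r}\psi(\pm r,0,0) \]
are not both zero.
\end{assumption}

A change of the origin only multiplies the propagator by a periodic scalar phase.
The limits $C_\pm$ always exist. For the ground state both are nonzero by the maximum principle.

We fix the Keldysh parameter $\gamma=\kappa\omega/\beta\in(0,\infty)$ and let $\omega\to0$.
This is a semiclassical limit in which $\omega$ takes the place of $\hbar$. We set
\[ a=\frac{\beta}{\omega}=\frac{\kappa}{\gamma},\qquad \sigma_0=\operatorname{arsinh}\gamma,\qquad \nu=\frac{a^2/4-E_0}{\omega}. \]
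Thus $\nu$ is the number of photons needed to reach the continuum. The Keldysh action is
\[ S_0=\frac{\kappa^2}{2}\left[\left(1+\frac{1}{2\gamma^2}\right)\sigma_0-\frac{\sqrt{1+\gamma^2}}{2\gamma}\right], \]
and the predicted ionization rate is
\begin{equation}\label{Gamma}
\Gamma=\frac{2\tanh\sigma_0}{\kappa^2}\,(C_+^2+C_-^2)\,\Sigma(\nu)\,\omega^{3/2}e^{-2S_0/\omega},
\end{equation}
where
\[ \Sigma(\nu)=\sum_{n\in\Z,\ n>\nu}e^{-2\sigma_0(n-\nu)}\int_0^{\sqrt{2(n-\nu)}}e^{y^2\tanh\sigma_0}dy. \]
The function $\Sigma$ is positive, continuous and $1$-periodic.
The exponent in \eqref{Gamma} is due to Keldysh~\cite{Ke}, and the prefactor to Perelomov--Popov--Terent'ev~\cite{PPT}.
This formula is the basis of the theory of ionization by strong laser fields (see Popruzhenko~\cite{Po} for a review).

Let $E_1,\dots,E_N$ be the distinct eigenvalues of $H$ other than $E_0$. They are negative.
We exclude the frequencies at which they are in multiphoton resonance with $E_0$.
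Such resonances are observed to enhance ionization (Freeman et al.~\cite{Fr}).

\begin{assumption}[non-resonance]
A number $0<\delta\le\frac12$ is fixed, and $\omega$ satisfies
$\dist((E_j-E_0)/\omega,\Z)\ge2\delta$ for $1\le j\le N$.
\end{assumption}

The excluded values of $1/\omega$ have upper density at most $4N\delta$.
Nothing is excluded if $H$ has only one eigenvalue.
Our first main theorem is the exponential decay law with the Keldysh rate:

\begin{thm}\label{T1}
Under Assumptions 1 and 2, there are real numbers $\lambda_\omega=E_0+o(\omega)$ such that
\[ \lim_{\omega\to0}\ \sup_{t\ge0}\left|\langle\psi,U(t,0)\psi\rangle-e^{-i\lambda_\omega t-\Gamma t/2}\right|=0. \]
\end{thm}

We next define resonances. Set $T=2\pi/\omega$ and $\cK=L^2(\R/T\Z,dt/T;L^2(\R^3))$.
The Floquet Hamiltonian $K=-i\partial_t+P(t)$ is the self-adjoint generator of the group
$(e^{-isK}u)(t)=U(t,t-s)u(t-s)$ on $\cK$ (Howland~\cite{Ho}).
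The points of $a^2/4+\omega\Z$ are called thresholds. Set $v=|V|^{1/2}$.
For small $\omega$, the cutoff resolvent $v(K-z)^{-1}v$ continues meromorphically from $\im z>0$ across each interval between consecutive thresholds (Lemma~\ref{LB}).
Its poles are the resonances.
Our second main theorem identifies $\Gamma$ as a resonance width:

\begin{thm}\label{T2}
Suppose that Assumptions 1 and 2 hold and that $\dist(\nu,\Z)$ is bounded below by a positive constant.
Then for small $\omega$ there is a resonance
\[ z_\omega=\lambda_\omega-\tfrac{i}{2}\Gamma+o(\Gamma). \]
\end{thm}

The proof also gives complete ionization when there is a single bound state.

\begin{thm}\label{T3}
Suppose that Assumption 1 holds and that $E_0$ is the only eigenvalue of $H$.
Then for all small $\omega$ the spectrum of $K$ is purely absolutely continuous.
In particular, $U(T,0)$ has no eigenvalues.
\end{thm}

Exponentially narrow resonances in a static field have a long history.
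Harrell--Simon~\cite{HaS} proved the Oppenheimer formula for the width in hydrogen, and Sigal~\cite{Si} proved exponential bounds for more general systems.
Herbst~\cite{He} related Stark resonances to the decay of the propagator.
For semiclassical shape resonances we refer to Helffer--Sj\"ostrand~\cite{HeSj}.
Kameoka~\cite{Ka} proved the Weyl law and the resonance expansion for Stark shape resonances with potentials that are not globally analytic (see Kameoka--Yoshida~\cite{KY} for magnetic fields).
That work is our starting point. Theorems~\ref{T1} and~\ref{T2} concern the propagator and the narrow resonances when the barrier oscillates.

Resonances in the AC Stark effect were constructed by Yajima~\cite{Y} and Graffi--Yajima~\cite{GY}.
There $\omega$ is fixed and $\beta\to0$, so a bounded number of photons is absorbed and perturbation theory applies.
Complete ionization for fields of arbitrary size was proved in special models by Costin--Lebowitz--Stucchio~\cite{CLS} and Costin--Lebowitz--Tanveer~\cite{CLT}.
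Exponentially small transition probabilities in the adiabatic theorem with a spectral gap were studied by Joye--Kunz--Pfister~\cite{JKP}, Nenciu~\cite{Ne} and Martinez~\cite{M}.
We are not aware of an earlier proof of \eqref{Gamma}, or of its exponent alone.

The derivation in \cite{Ke}, \cite{PPT} expresses the ionization amplitude through the solution on $\operatorname{supp}V$ and then replaces this solution by $e^{-iE_0t}\psi$.
This is the strong field approximation.
The replacement makes an error of order $\omega$, while the amplitude to be computed is of order $e^{-S_0/\omega}$.
One has to exclude that the electron returns to the potential, in real or in imaginary time, and then escapes at a lower cost.

For this we view the problem as a shape resonance problem in the energy variable $E=E_0+k\omega$, where $k$ is the number of absorbed photons.
The well is at $E_0$, the barrier is $E_0<E<0$, and $S_0$ is the Agmon distance across it.
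Exponential weights in the variable dual to time go back to Martinez~\cite{M} and Nakamura~\cite{Na}.
Our main observation is that a path which returns to the potential under the barrier has strictly larger action (Lemma~\ref{LTheta}).
This allows a weight which grows faster than the Agmon distance.
Returns in real time are controlled by dispersion.
It follows that the strong field approximation has relative error $\cO(\omega^{1/4})$ (Proposition~\ref{PSFA}).
The remaining saddle point calculation is that of \cite{PPT}.

\begin{remark}
We do not treat Coulomb tails, other polarizations, or the frequencies excluded by Assumption 2.
We also make no claim of uniformity as $\gamma\to0$ or $\gamma\to\infty$.
\end{remark}

Section 2 introduces the Birman--Schwinger operator and defines the resonances.
Section 3 contains the Agmon estimates in the photon number.
The ionization rate is computed in section 4.
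Theorems~\ref{T1}, \ref{T2} and~\ref{T3} are proved in section 5.

\section{Definition of resonances}
Assumptions 1 and 2 are in force from now on, and $\omega$ is small.
The constants $C,c>0$ are independent of $\omega$ and of the Fourier indices.
Inner products are antilinear in the first argument.

\subsection{The free propagator in complex time}
Set $A(t)=-a\sin\omega t$ and $p(t)=(p_1+A(t),p_2,p_3)$ for $p\in\R^3$.
For $V=0$ the Schr\"odinger equation is solved by the Volkov waves
\[ w_p(t,x)=\exp\Big(ip(t)\cdot x-\frac i2\int_0^tp(t')^2dt'\Big), \]
where $p(t)^2=p(t)\cdot p(t)$ also for complex $t$.
Integration over $p$ shows that the propagator for $V=0$ is
\begin{equation}\label{U0}
U_0(t,t')=e^{-i\Theta}e^{ibx_1}e^{is\Delta/2}e^{-ib'x_1},\qquad s=t-t',
\end{equation}
where
\[ \Av=\frac1s\int_{t'}^tA,\quad b=A(t)-\Av,\quad b'=A(t')-\Av,\quad \Theta=\frac12\int_{t'}^t(A-\Av)^2. \]
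The propagator $U$ is obtained from $U_0$ by the Dyson series.

The functions $b,b',\Theta$ are entire in $(t,t')$.
In a fixed strip $|\im\omega t|,|\im\omega t'|\le L$ we have
\begin{equation}\label{bTheta}
\begin{gathered}
|b|+|b'|\le C_L\min\{1,\omega|s|\},\qquad |\Theta|\le C_L\omega^2|s|^3,\\
b=-\tfrac12\beta s\cos\omega t+\cO(\omega^2|s|^2),\qquad b'=\tfrac12\beta s\cos\omega t+\cO(\omega^2|s|^2).
\end{gathered}
\end{equation}
For $\im s\le0$, the operator $e^{is\Delta/2}$ is a contraction whose kernel is bounded by $|2\pi s|^{-3/2}$.
Since $v$ has compact support, $vU_0(t,t')v$ is holomorphic for $\im s<0$ and strongly continuous up to $\im s=0$.
In the strip it satisfies
\begin{equation}\label{disp}
\|vU_0(t,t')v\|\le C_L(1+|s|)^{-3/2}e^{\im\Theta}.
\end{equation}
We set $W(\rho)=\frac{a^2}{2}\int_0^\rho\sinh^2y\,dy$.

\begin{lemma}\label{LTheta}
Let $\omega t=\tau+i\rho$ and $\omega t'=\tau'+i\rho'$ with $0\le\rho\le\rho'$.

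(1) If $\rho=0$, then $\omega\im\Theta\le W(\rho')\cos^2\tau'$.

(2) If $\tau=\tau'$, then $\omega\im\Theta\le W(\rho')-W(\rho)-\frac{a^2}{8}(\rho'-\rho)\rho'^2$.
\end{lemma}
\begin{proof}
We have $\frac12\int_{t'}^t(p_1+A)^2=\Theta+\frac s2(p_1+\Av)^2$ for every $p_1$.
The choice $p_1=-\re\Av$ gives
\begin{equation}\label{ImTheta}
\im\Theta=\frac12\im\int_{t'}^t(p_1+A)^2-\frac12|\im s|(\im\Av)^2.
\end{equation}
At the time $(\tau'+iy)/\omega$ we have
\[ \re(p_1+A)^2\ge-(\im A)^2=-a^2\cos^2\tau'\sinh^2y. \]
Thus the vertical segment from $y=\rho'$ down to $y=\rho$ contributes at most $\omega^{-1}(W(\rho')-W(\rho))\cos^2\tau'$ to the first term of \eqref{ImTheta}.
A segment of the real axis contributes nothing. This proves (1).

In case (2) we have $\im\Av=-a\mu\cos\tau$, where $\mu$ is the mean of $\sinh$ over $[\rho,\rho']$. Hence
\[ \omega\im\Theta\le\Big(W(\rho')-W(\rho)-\frac{a^2}{2}(\rho'-\rho)\mu^2\Big)\cos^2\tau. \]
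The expression in parentheses is nonnegative by the Schwarz inequality, and $\mu\ge\rho'/2$.
\end{proof}

The last term in (2) is the additional action of a path which returns to the potential.

\subsection{The Birman--Schwinger operator}
We write $V=vJv$, where $J=1$ on $\{V\ge0\}$ and $J=-1$ elsewhere.
Let $K_0=K-V$ be the Floquet Hamiltonian for $V=0$. For $\im z\ge0$ we set $M(z)=J+B(z)$, where
\[ (B(z)u)(t)=i\int_0^\infty e^{izs}vU_0(t,t-s)v\,u(t-s)\,ds. \]
By \eqref{disp}, $B(z)$ is norm continuous on $\im z\ge0$ and $\|B(z)\|\le C$.
For $\im z>0$ we have $B(z)=v(K_0-z)^{-1}v$, and the resolvent equation gives
\begin{equation}\label{Minv}
M(z)^{-1}=J-Jv(K-z)^{-1}vJ.
\end{equation}

Set $R_0(E)=(-\frac12\Delta-E)^{-1}$ and $M_0(E)=J+vR_0(E+i0)v$ for $E\in\R$.
We recall some standard facts (see \cite[Chapter 3]{DZ}).
The operator $vR_0(E+i0)v$ is compact, is norm continuous in $E$, and tends to zero as $|E|\to\infty$.
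By Rellich's theorem and Assumption 1, $M_0(E)$ is invertible for $E\ge0$.
For $E<0$ it is self-adjoint and analytic, and the analogue of \eqref{Minv} holds. Thus
\begin{equation}\label{M0}
\|M_0(E)^{-1}\|\le C+C\max_{0\le j\le N}|E-E_j|^{-1},\qquad E\in\R.
\end{equation}
The map $f\mapsto Jvf$ is a bijection from $\ker(H-E_j)$ onto $\ker M_0(E_j)$, and $R_0(E_j)Vf=-f$.
Set $X(E)=vR_0(E)x_1R_0(E)v$ for $E<0$. Then for $f,f'\in\ker(H-E_j)$,
\begin{equation}\label{forms}
\langle Jvf,M_0'(E_j)Jvf'\rangle=\langle f,f'\rangle,\qquad
\langle Jvf,X(E_j)Jvf'\rangle=\langle f,x_1f'\rangle.
\end{equation}

We expand $u\in\cK$ as $u=\sum_ku_ke_k$ with $e_k(t)=e^{-ik\omega t}$.
For real $\lambda$ we set $\lambda_k=\lambda+k\omega$ and define the perturbation $Y=Y(\lambda)$ by
\[ M(\lambda)u=\sum_k(M_0(\lambda_k)u_k)e_k+Yu. \]

\begin{lemma}\label{LB}
(1) For real $\lambda$, $\|Y\|\le C\omega^{1/3}$, and $M(\lambda)$ is Fredholm with index $0$.

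(2) The operator $B(z)$ continues holomorphically across each interval between consecutive thresholds.
If $\lambda\in\R$ has distance at least $c\omega$ from the thresholds, then $\|B(z)\|\le C\omega^{-2}$ for $|z-\lambda|<\omega^2$.
\end{lemma}
\begin{proof}
By \eqref{U0} and \eqref{bTheta},
\[ \|Y\|\le C\int_0^\infty(1+s)^{-3/2}\min\{1,\omega s+\omega^2s^3\}ds\le C\omega^{1/3}. \]
Thus $J+Y$ is invertible. The difference $M(\lambda)-J-Y=\bigoplus_kvR_0(\lambda_k+i0)v$ is compact. This proves (1).

The unitary operator $\mathcal{W}(t)=U_0(t,0)e^{it(-\Delta/2+a^2/4)}$ is $T$-periodic.
It is the product of a scalar phase, $e^{iA(t)x_1}$ and a translation of length $\cO(\omega^{-1})$. We have
\begin{equation}\label{KH}
\mathcal{W}^*K_0\mathcal{W}=-i\partial_t-\tfrac12\Delta+a^2/4.
\end{equation}
Hence $B(z)=v\mathcal{W}\bigoplus_nR_0(\zeta_n)\mathcal{W}^*v$ with $\zeta_n=z+n\omega-a^2/4$.
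Only the restriction of the kernel $e^{i\sqrt{2\zeta_n}|x-y|}/(2\pi|x-y|)$ to a ball of radius $C/\omega$ enters this formula.
This gives the continuation.
In the disc in (2) we have $\im\sqrt{2\zeta_n}\ge-C\omega^{3/2}$ for all $n$.
The restricted kernel is then bounded by $C/|x-y|$, so its norm is $\cO(\omega^{-2})$.
\end{proof}

By \eqref{Minv} and the analytic Fredholm theorem, $v(K-z)^{-1}v$ continues meromorphically across these intervals.
The resonances are the poles of $M(z)^{-1}$.

\section{Agmon estimates in the photon number}
In this section and the next, $\lambda$ belongs to the interval
\[ I=[E_0-\delta\omega,E_0+\delta\omega], \]
and all estimates are uniform in $\lambda\in I$. We abbreviate $M=M(\lambda)$.

\subsection{The weight}
We set
\[ D(E)=\max_{0\le\rho\le\sigma_0}(-E\rho-W(\rho)) \]
and denote the maximizer by $\sigma(E)$.
Thus $\sigma(E)=\sigma_0$ for $E\le E_0$, $a\sinh\sigma(E)=\sqrt{-2E}$ for $E_0\le E\le0$, and $\sigma(E)=0$ for $E\ge0$.
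We have $D'=-\sigma$, $D(0)=0$ and $D(E_0)=S_0$.
On $[E_0,0]$, the function $D$ is the Agmon distance to the continuum.
The function $\widehat D=\min\{D,S_0\}$ satisfies $\widehat D(E)\le C\sigma(E)^3$.

Set $L=2\sigma_0+1$.
Fix $0<\varepsilon<1$ such that $C_{L+\sigma_0}\varepsilon^2\le a^2/4$, with the constant from \eqref{bTheta}.
For $0<\eta<1$ we define the weight
\[ \Phi(E)=\min\{S_0,\ (1+\eta)(S_0-\widehat D(E))\}. \]
It is nondecreasing and $2\sigma_0$-Lipschitz. It vanishes for $E\le E_0$.
It first reaches the value $S_0$ at a point $E_\sharp<0$, and $E_\sharp\to0$ as $\eta\to0$.
We fix $\eta$ so small that
\begin{equation}\label{eta}
E_\sharp>\max_{0\le j\le N}E_j,\qquad \eta\widehat D(E)\le\frac{a^2}{16}\varepsilon\sigma(E)^3\quad\text{for all }E.
\end{equation}

For fixed $0<\theta\le1$ we use the norm
\[ \|u\|_\theta^2=\sum_ke^{2\theta\Phi(\lambda_k)/\omega}\|u_k\|^2 \]
on $\cK$, and the corresponding norm on sequences. Note that $\|u\|\le\|u\|_\theta\le e^{\theta S_0/\omega}\|u\|$.
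We denote by $u^\sharp$ the part of $u$ with $\lambda_k>E_\sharp$, so that $\|u^\sharp\|_\theta=e^{\theta S_0/\omega}\|u^\sharp\|$.

The sum $D+\Phi$ equals $S_0+\sigma_0(E_0-E)$ for $E\le E_0$, and it equals $S_0+\eta(S_0-D(E))$ for $E_0\le E\le E_\sharp$.
Thus $D+\Phi\ge S_0+c|E-E_0|$ for $E\le E_\sharp$.
Since $D+\theta\Phi\ge\theta(D+\Phi)$, the Schwarz inequality gives
\begin{equation}\label{sum}
\sum_{\lambda_k\le E_\sharp}e^{-D(\lambda_k)/\omega}\|u_k\|\le Ce^{-\theta S_0/\omega}\|u\|_\theta.
\end{equation}

\subsection{Weighted estimate of the perturbation}
The first order part of $Y$ is the operator
\[ Y_1u=-\beta\cos(\omega t)\sum_{\lambda_k\le E_\sharp}(X(\lambda_k)u_k)e_k. \]
Since $\Phi$ is Lipschitz, $\|Y_1u\|_\theta\le C\omega\|u\|_\theta$.

\begin{prop}\label{PY}
For every $u\in\cK$ we have $Yu=Y_1u+u'+u''$, where
\[ \|u'\|_\theta\le C\omega^2\|u\|_\theta,\qquad
e^{\theta S_0/\omega}\|u''\|\le C\omega\|u\|_\theta+C\omega^{1/3}\|u^\sharp\|_\theta. \]
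\end{prop}
\begin{proof}
By Lemma~\ref{LB}, the term $Yu^\sharp$ may be included in $u''$.
Take $k$ with $\lambda_k\le E_\sharp$ and set $\sigma_k=\sigma(\lambda_k)$.
Then $0<\sigma(E_\sharp)\le\sigma_k\le\sigma_0$. For $f\in L^2(\R^3)$ and real $t$,
\[ (B(\lambda)(fe_k))(t)=e_k(t)\,i\int_0^\infty e^{i\lambda_ks}vU_0(t,t-s)vf\,ds. \]
By \eqref{disp} and Lemma~\ref{LTheta}(1), we may deform the contour to the segment from $0$ to $-i\sigma_k/\omega$ followed by the half line $-i\sigma_k/\omega+[0,\infty)$.
The segment contributes
\begin{equation}\label{vert}
e_k(t)\int_0^{\sigma_k/\omega}e^{\lambda_ky}vU_0(t,t+iy)vf\,dy.
\end{equation}
The integrand is entire and periodic in $t$.
We split \eqref{vert} at $\omega y=\varepsilon\sigma_k$ and estimate the three resulting pieces.

\emph{The half line.}
We have $\lambda_k\sigma_k+W(\sigma_k)=-D(\lambda_k)$.
By \eqref{disp} and Lemma~\ref{LTheta}(1), the norm of this piece is at most
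\[ Ce^{-D(\lambda_k)/\omega}\|f\|\int_0^\infty(\omega^{-1}+s)^{-3/2}e^{-W(\sigma_k)\sin^2(\omega(t-s))/\omega}ds. \]
The integral of the exponential over one period is $\cO(\omega^{-1/2})$.
Summing over the periods, we obtain the bound $C\omega e^{-D(\lambda_k)/\omega}\|f\|$.
By \eqref{sum}, the sum of these pieces over $k$ may be included in $u''$.

\emph{The part $\omega y\le\varepsilon\sigma_k$.}
Let $|\im\omega t|\le L$. Since $|\lambda_k|\ge a^2\sigma_k^2/2$, the choice of $\varepsilon$ gives $|\Theta|\le|\lambda_k|y/2$.
By \eqref{U0} and \eqref{bTheta},
\begin{align*}
vU_0(t,t+iy)v={}&ve^{y\Delta/2}v-\frac{\beta y}{2}\cos(\omega t)\,v(x_1e^{y\Delta/2}+e^{y\Delta/2}x_1)v\\
&+\cO\big(\omega^2(1+y)^4e^{|\lambda_k|y/2}\big).
\end{align*}
We multiply by $e^{\lambda_ky}$ and integrate.
In the first two terms the integral may be extended to $y=\infty$ with an error $\cO(e^{-c/\omega})$.
Since $[x_1,R_0]$ commutes with $R_0$, we have $x_1R_0^2+R_0^2x_1=2R_0x_1R_0$. The integral is therefore
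\[ vR_0(\lambda_k)v-\beta\cos(\omega t)X(\lambda_k)+\cO(\omega^2), \]
uniformly in the strip.
The first term is subtracted in the definition of $Y$, and the second gives $Y_1$.
The remainder is holomorphic in the strip, so its matrix element from $e_k$ to $e_l$ is $\cO(\omega^2e^{-L|l-k|})$.
The ratio of the weights is at most $e^{(L-1)|l-k|}$.
By the Schur test, the remainder may be included in $u'$.

\emph{The part $\varepsilon\sigma_k\le\omega y\le\sigma_k$.}
For fixed $y$, the matrix element from $e_k$ to $e_l$ is
\[ Z_{lk}=\frac1T\int_0^Te^{i(l-k)\omega t}e^{\lambda_ky}vU_0(t,t+iy)v\,dt. \]
We claim that
\begin{equation}\label{Zlk}
e^{\theta(\Phi(\lambda_l)-\Phi(\lambda_k))/\omega}\|Z_{lk}\|\le Ce^{-c/\omega-c|l-k|}.
\end{equation}
Given this, the Schur test shows that the integral over $y$ may be included in $u'$, which finishes the proof.

A shift of the contour to $\im\omega t=\pm1$ bounds the left side of \eqref{Zlk} by $Ce^{C/\omega-|l-k|}$.
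This proves \eqref{Zlk} when $\omega|l-k|$ exceeds a large constant.
It is therefore enough to prove the bound $Ce^{-c/\omega}$ for all $l$.

If $l<k$, the ratio of the weights is at most $1$, and we keep the contour real.
By Lemma~\ref{LTheta}(1) and the convexity of $W$, we have $\|Z_{lk}\|\le Ce^{h/\omega}$ with
\[ h=\lambda_k\omega y+W(\omega y)\le-\frac{\omega y}{\sigma_k}D(\lambda_k)\le-\varepsilon D(E_\sharp). \]

If $l\ge k$, we shift the contour to $\im\omega t=\rho=\sigma_k-\omega y$.
By Lemma~\ref{LTheta}(2), we have $\|Z_{lk}\|\le Ce^{h/\omega}$ with
\begin{align*}
h&=-(\lambda_l-\lambda_k)\rho+\lambda_k\omega y+W(\sigma_k)-W(\rho)-\frac{a^2}{8}\omega y\sigma_k^2\\
&\le-D(\lambda_k)+D(\lambda_l)-\frac{a^2}{8}\varepsilon\sigma_k^3.
\end{align*}
Here we used $-\lambda_l\rho-W(\rho)\le D(\lambda_l)$. On the other hand,
\[ 0\le\Phi(\lambda_l)-\Phi(\lambda_k)\le D(\lambda_k)-D(\lambda_l)+\eta\widehat D(\lambda_k). \]
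By \eqref{eta}, we obtain $h+\theta(\Phi(\lambda_l)-\Phi(\lambda_k))\le-\frac{a^2}{16}\varepsilon\sigma(E_\sharp)^3$. This proves \eqref{Zlk}.
\end{proof}

\subsection{Resolvent estimate}
Set $\phi=Jv\psi$. Let $Q$ be the orthogonal projection of $\cK$ onto the orthogonal complement of $\phi e_0$.

\begin{prop}\label{PR}
For every $u\in\cK$,
\[ \|Qu\|_\theta\le C\omega^{-1}\|QMu\|_\theta+C\omega^{1/4}\|u\|_\theta,\qquad
\|u^\sharp\|_\theta\le C\|QMu\|_\theta+C\omega\|u\|_\theta. \]
In particular, $QMQ$ is invertible on $\operatorname{Ran}Q$ and $\|(QMQ)^{-1}\|\le C\omega^{-1}e^{\theta S_0/\omega}$.
\end{prop}
\begin{proof}
Set $F=\|QMu\|_\theta$. We call the identity
\[ M_0(\lambda_k)u_k+(Yu)_k=(Mu)_k \]
the $k$-th row. Note that $Mu-QMu$ is a multiple of $\phi e_0$.
Fix $E_\flat$ with $\max_jE_j<E_\flat<E_\sharp$, and let $u^\flat$ be the part of $u$ with $\lambda_k>E_\flat$.
By \eqref{M0} and Proposition~\ref{PY},
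\[ \|u^\flat\|_\theta\le CF+C\omega\|u\|_\theta+C\omega^{1/3}\|u^\flat\|_\theta. \]
We absorb the last term and obtain the second estimate.
On the rows with $\lambda_k\le E_\flat$ we have $\Phi(\lambda_k)\le\Phi(E_\flat)<S_0$, so the contribution of $u''$ is exponentially small.
On these rows we thus have, in the weighted norm,
\begin{equation}\label{low}
Yu=Y_1u+\cO(\omega^2)\|u\|_\theta=\cO(\omega)\|u\|_\theta.
\end{equation}

Set $r=\omega^{3/4}$ and $\Lambda_j=\{k\mid|\lambda_k-E_j|\le r\}$ for $0\le j\le N$.
Take an orthonormal basis $\{\psi_j^i\}_i$ of $\ker(H-E_j)$ with $\langle\psi_j^i,x_1\psi_j^{i'}\rangle=\mu_j^i\delta_{ii'}$, and set $\phi_j^i=Jv\psi_j^i$.
For $j=0$ we take $\psi$ itself, and the corresponding $\mu$ is zero by Assumption 1.
For $k\in\Lambda_j$ we write
\[ u_k=\sum_ic^i_{j,k}\phi_j^i+u_k^\perp,\qquad u_k^\perp\perp\ker M_0(E_j). \]
We set $c^i_{j,k}=0$ for $k\notin\Lambda_j$, and $u_k^\perp=u_k$ for $k\notin\bigcup_j\Lambda_j$.

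For $k\in\Lambda_j$, project the $k$-th row onto the orthogonal complement of $\ker M_0(E_j)$, on which $M_0(E_j)$ is invertible.
The projection removes the multiple of $\phi e_0$.
Since $M_0(\lambda_k)=M_0(E_j)+\cO(r)$, we obtain
\begin{equation}\label{win}
\|(u_k^\perp)_{k\in\Lambda_j}\|_\theta\le CF+Cr\|u\|_\theta.
\end{equation}
On the other rows with $\lambda_k\le E_\flat$ we use \eqref{low} and the bound $\|M_0(\lambda_k)^{-1}\|\le C/r$.
Together with the estimate of $u^\flat$, this gives
\begin{equation}\label{perp}
\|u^\perp\|_\theta\le Cr^{-1}F+C\omega^{1/4}\|u\|_\theta.
\end{equation}

It remains to estimate $c_k=c^i_{j,k}$ for fixed $j$ and $i$. Write $\mu=\mu_j^i$. By \eqref{forms}, for $k\in\Lambda_j$,
\begin{align*}
\langle\phi_j^i,M_0(\lambda_k)u_k\rangle&=(\lambda_k-E_j)c_k+\cO(r^2\|u_k\|+r\|u_k^\perp\|),\\
\langle\phi_j^i,(Y_1u)_k\rangle&=-\frac{\beta\mu}{2}(c_{k-1}+c_{k+1})+\sum_\pm\cO(\omega r\|u_{k\pm1}\|+\omega\|u_{k\pm1}^\perp\|).
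\end{align*}
We set
\[ (\mathcal{T}c)_k=\frac{\lambda_k-E_j}{\omega}c_k-\frac{a\mu}{2}(c_{k-1}+c_{k+1}),\qquad k\in\Z. \]
Then \eqref{low}, \eqref{win} and \eqref{perp} imply
\begin{equation}\label{Tc}
\|((\mathcal{T}c)_k)_{k\in\Lambda_j}\|_\theta\le C\omega^{-1}F+C\omega^{1/4}\|u\|_\theta,
\end{equation}
where the index $k=0$ is omitted if $j=0$.

If $j=0$, then $\mu=0$ and $|\lambda_k-E_0|\ge\omega/2$ for $k\ne0$. Thus \eqref{Tc} bounds $(c_k)_{k\ne0}$.

Let $j\ge1$. On the function $\sum_kc_ke^{-ik\tau}$, the operator $\mathcal{T}$ acts as
\[ e^{-ia\mu\sin\tau}\Big(i\partial_\tau+\frac{\lambda-E_j}{\omega}\Big)e^{ia\mu\sin\tau}. \]
The outer factors are entire in $\tau$, so they are uniformly bounded for $\|\cdot\|_\theta$.
By Assumption 2, the inverse of the middle factor has norm at most $1/\delta$.
Hence $\|c\|_\theta\le C\|\mathcal{T}c\|_\theta$.
The entries of $\mathcal{T}c$ outside $\Lambda_j$ are bounded multiples of the values of $c$ at the two endpoints of $\Lambda_j$.
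At these endpoints $|\lambda_k-E_j|/\omega\ge\omega^{-1/4}/2$.
By the definition of $\mathcal{T}$, the weighted endpoint values are thus at most
\[ C\omega^{1/4}\big(\|c\|_\theta+\|((\mathcal{T}c)_k)_{k\in\Lambda_j}\|_\theta\big). \]
After absorbing the first term, we see that \eqref{Tc} bounds $\|c\|_\theta$.

These bounds and \eqref{perp} prove the first estimate.
For $u\in\operatorname{Ran}Q$ it gives $\|u\|_\theta\le C\omega^{-1}\|QMu\|_\theta$.
Since $QMQ$ is Fredholm with index $0$ by Lemma~\ref{LB}, it is invertible.
\end{proof}

We may now define, for $z\in I$ and for $z$ near $I$ in the upper half plane,
\begin{equation}\label{Schur}
u(z)=\phi e_0-(QM(z)Q)^{-1}QM(z)\phi e_0,\qquad m(z)=\langle\phi e_0,M(z)u(z)\rangle.
\end{equation}
The function $m$ is the Schur complement of $QM(z)Q$.
It is continuous up to $I$, and $M(z)$ is invertible if and only if $m(z)\ne0$.
Since $QM(z)u(z)=0$, we also have $m(z)=\langle u(z),M(z)u(z)\rangle$.
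Proposition~\ref{PR} with $\theta=1$ and the bound $\|\phi e_0\|_1\le C$ give
\begin{equation}\label{state}
\|u(\lambda)-\phi e_0\|_1\le C\omega^{1/4},\qquad \|u(\lambda)^\sharp\|\le C\omega e^{-S_0/\omega}.
\end{equation}

\section{The ionization rate}
In this section we compute $\im m$ on $I$.

\subsection{Outgoing amplitudes}
The energy shell at $\lambda$ is the union of the spheres
\[ \tfrac12|p|^2+a^2/4=\lambda+n\omega,\qquad n\in\Z. \]
We equip each sphere with the measure $(2\pi)^{-3}|p|\,d\Omega$, where $d\Omega$ is the solid angle.
For $p$ on the shell, $e^{i\lambda t}w_p$ is $T$-periodic. We define the outgoing amplitude of $u\in\cK$ by
\[ \cF u(p)=\frac1T\int_0^T\!\!\int\overline{w_p(t,x)}e^{-i\lambda t}v(x)u(t,x)\,dxdt \]
and denote by $\|\cF u\|$ its $L^2$ norm on the shell.

\begin{lemma}\label{LF}
We have $\im\langle u,Mu\rangle=\pi\|\cF u\|^2$, and hence $\|\cF\|\le C$. If $\lambda_k\le E_\sharp$, then
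\[ \|\cF(fe_k)\|\le C\omega^{3/4}e^{-D(\lambda_k)/\omega}\|f\|. \]
\end{lemma}
\begin{proof}
With $\widehat g(\xi)=\int e^{-ix\cdot\xi}g(x)dx$, we have
\begin{equation}\label{amp}
\cF(fe_k)(p)=\frac1T\int_0^T\exp\Big(i\int_0^t\big(\tfrac12p(t')^2-\lambda_k\big)dt'\Big)\widehat{vf}(p(t))\,dt.
\end{equation}
The integrand is entire and periodic. We shift the contour to $\omega t=\tau+i\rho$ with $0<\rho\le\sigma_0$.
There $|\widehat{vf}(p(t))|\le C\|f\|$, and the exponential has modulus $e^{h/\omega}$, where
\begin{align*}
h={}&\lambda_k\rho+W(\rho)-W(\rho)\sin^2\tau\\
&-\frac{\rho}{2}(p_2^2+p_3^2)-\frac12\int_0^\rho(p_1-a\sin\tau\cosh y)^2dy.
\end{align*}
The last three terms form a negative definite quadratic form in $(\sin\tau,p)$. Thus for $\sigma(E_\sharp)\le\rho\le\sigma_0$,
\begin{equation}\label{gauss}
h\le\lambda_k\rho+W(\rho)-c(\sin^2\tau+|p|^2).
\end{equation}
For $\lambda_k\le E_\sharp$, the choice $\rho=\sigma(\lambda_k)$ gives
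\[ |\cF(fe_k)(p)|\le C\omega^{1/2}e^{-D(\lambda_k)/\omega-c|p|^2/\omega}\|f\|. \]
The integral of $e^{-2c|p|^2/\omega}$ over the shell is $\cO(\omega^{1/2})$. This proves the last assertion.

By \eqref{KH}, the functions $e^{i\lambda t}w_p$ diagonalize $K_0$, and $\|\cF u\|^2$ is the spectral density of $vu$ for $K_0$ at $\lambda$.
If $u$ has finitely many Fourier modes, this density is continuous in $\lambda$ by \eqref{gauss}.
Stone's formula then gives the identity for such $u$.
It extends to $\cK$ because $B(\lambda)$ is bounded.
\end{proof}

\subsection{The strong field approximation}
The function $\cF(\phi e_0)$ is the amplitude used in \cite{PPT}, since $v\phi=V\psi$.
It has the following asymptotics.

\begin{lemma}\label{LPPT}
Uniformly for $\lambda=E_0+\omega\xi\in I$,
\[ 2\pi\|\cF(\phi e_0)\|^2=\Gamma\,e^{2\xi\sigma_0}\frac{\Sigma(\nu-\xi)}{\Sigma(\nu)}(1+o(1)). \]
\end{lemma}
\begin{proof}
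We use \eqref{amp} with $k=0$ on the contour $\im\omega t=\sigma_0$.
By \eqref{gauss}, only $|p|=\cO(\sqrt\omega)$ and the neighborhoods of $\omega t=i\sigma_0$ and $\omega t=\pi+i\sigma_0$ contribute.
The exponential in \eqref{amp} is $e^{i\mathcal{S}(\omega t,p)/\omega}$, where
\[ \mathcal{S}(\tau,p)=\Big(\frac12|p|^2-\lambda\Big)\tau+ap_1(\cos\tau-1)+\frac{a^2}{2}\int_0^\tau\sin^2y\,dy. \]
Set $\alpha=a\cosh\sigma_0$. Then $a\sinh\sigma_0=\kappa$ and $\kappa/\alpha=\tanh\sigma_0$.
For $p=\sqrt\omega\,q$ and $\tau=i\sigma_0+\sqrt\omega\,\vartheta$ with bounded $q$ and $\vartheta$,
\[ \frac{i}{\omega}\mathcal{S}=-\frac{S_0}{\omega}+\xi\sigma_0+\frac{i(\alpha-a)q_1}{\sqrt\omega}-\frac{\sigma_0}{2}|q|^2+\kappa q_1\vartheta-\frac{\kappa\alpha}{2}\vartheta^2+\cO(\sqrt\omega). \]
The second point is reduced to the first by the identity
\[ \mathcal{S}(\pi+\tau,p)=\pi n\omega-2ap_1+\mathcal{S}(\tau,-p), \]
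which holds on the $n$-th sphere.
The formula $\psi=-R_0(E_0)V\psi$ gives
\[ \int e^{\pm\kappa x_1}V\psi\,dx=-2\pi C_\pm. \]
Thus $\widehat{V\psi}(p(t))$ tends to $-2\pi C_-$ at the first point and to $-2\pi C_+$ at the second.
We integrate in $\vartheta$ and use \eqref{gauss} for domination. The result is
\begin{align*}
\cF(\phi e_0)(\sqrt\omega\,q)=-\Big(\frac{2\pi\omega}{\kappa\alpha}\Big)^{1/2}e^{-S_0/\omega+\xi\sigma_0}
\Big[&e^{-(\sigma_0|q|^2-q_1^2\tanh\sigma_0)/2}e^{-iaq_1/\sqrt\omega}\\
&\times\big(C_-e^{i\alpha q_1/\sqrt\omega}+(-1)^nC_+e^{-i\alpha q_1/\sqrt\omega}\big)\\
&+o(1)e^{-c|q|^2}\Big].
\end{align*}
The $n$-th sphere has radius $q_n=\sqrt{2(n-\nu+\xi)}$ in the variable $q$.
For a function $g$ of $q_1$ we have $q_n\int g\,d\Omega=2\pi\int_{-q_n}^{q_n}g(y)dy$.
The cross term in the squared modulus contains the factor $\cos(2\alpha y/\sqrt\omega)$.
An integration by parts shows that its sum over $n$ is $\cO(\sqrt\omega)$ relative to the other terms. These give
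\[ 2\pi\|\cF(\phi e_0)\|^2=\frac{2\omega^{3/2}}{\kappa\alpha}e^{-2S_0/\omega+2\xi\sigma_0}\big((C_+^2+C_-^2)\Sigma(\nu-\xi)+o(1)\big). \]
Since $\Sigma$ is bounded below by a positive constant, the lemma follows from \eqref{Gamma}.
\end{proof}

\begin{prop}\label{PSFA}
Uniformly for $\lambda=E_0+\omega\xi\in I$,
\[ \|\cF u(\lambda)-\cF(\phi e_0)\|\le C\omega^{1/4}\|\cF(\phi e_0)\| \]
and
\begin{equation}\label{Imm}
\im m(\lambda)=\frac{\Gamma}{2}\,e^{2\xi\sigma_0}\frac{\Sigma(\nu-\xi)}{\Sigma(\nu)}(1+o(1)).
\end{equation}
\end{prop}
\begin{proof}
Set $w=u(\lambda)-\phi e_0$. Lemma~\ref{LF}, \eqref{sum} and \eqref{state} give
\[ \|\cF w\|\le C\omega^{3/4}e^{-S_0/\omega}\|w\|_1+C\|w^\sharp\|\le C\omega e^{-S_0/\omega}. \]
On the other hand, $\|\cF(\phi e_0)\|\ge c\,\omega^{3/4}e^{-S_0/\omega}$ by Lemma~\ref{LPPT}.
This proves the first assertion.
The second follows from $\im m(\lambda)=\pi\|\cF u(\lambda)\|^2$.
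\end{proof}

\section{Exponential decay and resonances}
The decay law is derived from the boundary values of $m$.
This use of a Schur complement is standard (see for instance Jensen--Nenciu~\cite{JN}).

\subsection{The line shape}
Set $g=|V|\psi/\|\phi\|^2$, so that $\langle\psi,g\rangle=1$.
By \eqref{Schur}, $M(z)u(z)=m(z)\|\phi\|^{-2}\phi e_0$. Hence \eqref{Minv} gives
\begin{equation}\label{mG}
\frac{1}{m(z)}=\frac{\langle\phi,J\phi\rangle}{\|\phi\|^4}-G(z),\qquad G(z)=\langle ge_0,(K-z)^{-1}ge_0\rangle.
\end{equation}
This formula extends $m$ to a holomorphic function on $\im z>0$ with $\im m>0$.

\begin{lemma}\label{LQ}
(1) $U(t,t')\psi=e^{-iE_0(t-t')}\psi+\cO(\omega)$ for $|t-t'|\le T$.

(2) $\|1_I(K)(g-\psi)e_0\|=\cO(\omega)$.

(3) $m(E_0+i\omega^{3/2})=i\omega^{3/2}(1+o(1))$.
\end{lemma}
\begin{proof}
The functions $x_1\psi$ and $g-\psi$ are orthogonal to $\psi$.
We can thus solve $(H-E_0)\psi_1=x_1\psi$ and $(H-E_0)\psi_2=g-\psi$ in $H^2(\R^3)$.
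The solutions decay exponentially since $V$ has compact support.
Set $\Psi(t)=\psi-\beta\cos(\omega t)\psi_1$. Then, in $L^2(\R^3)$ and uniformly in $t$,
\[ (-i\partial_t+P(t)-E_0)\Psi=\cO(\omega^2),\qquad (P(t)-E_0)\psi_2=g-\psi+\cO(\omega). \]
The first relation and Duhamel's formula give (1). The second relation gives (2).
For $z=E_0+i\omega^{3/2}$, the two relations imply
\[ \omega^{3/2}(K-z)^{-1}\psi e_0=i\psi e_0+\cO(\omega^{1/2}),\qquad \omega^{3/2}(K-z)^{-1}(g-\psi)e_0=\cO(\omega). \]
Thus $\omega^{3/2}G(z)\to i$, and (3) follows from \eqref{mG}.
\end{proof}

\begin{prop}\label{PL}
There are real numbers $\lambda_\omega$ with $|\lambda_\omega-E_0|\le\omega^{3/2}$ such that
\[ \widetilde m(\zeta)=\Gamma^{-1}m(\lambda_\omega+\Gamma\zeta)\longrightarrow\zeta+\tfrac i2\qquad(\omega\to0), \]
both locally uniformly in $\im\zeta>0$ and in $L^2_{\mathrm{loc}}(\R)$.
Moreover, $\im\widetilde m\to\frac12$ locally uniformly on $\R$.
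\end{prop}
\begin{proof}
Since $m$ is continuous up to $I$, its Herglotz representation gives $m=m_1+m_2$ with
\[ m_1(z)=\frac1\pi\int_I\frac{\im m(\lambda)}{\lambda-z}d\lambda,\qquad
m_2'(z)=b_0+\int\frac{d\varrho(\lambda)}{(\lambda-z)^2}. \]
Here $b_0\ge0$, $\varrho$ is a positive measure vanishing on the interior of $I$, and $m_2$ is real on this interior.
For $|z-E_0|\le2\omega^{3/2}$ we therefore have $m_2'(z)=m_2'(E_0)(1+\cO(\omega^{1/2}))$.
By \eqref{Imm}, $m_1(z)=\cO(\Gamma\log\Gamma^{-1})=o(\omega^{3/2})$ for $\im z\ge\Gamma$.
Lemma~\ref{LQ}(3) now shows that
\[ m_2'(E_0)=1+o(1),\qquad m_2(E_0)=o(\omega^{3/2}). \]
It follows that $\re m(\lambda+i\Gamma)$ changes sign on $|\lambda-E_0|\le\omega^{3/2}$.
We let $\lambda_\omega$ be a zero of this function.

Set $f(x)=\im\widetilde m(x)$ if $\lambda_\omega+\Gamma x\in I$, and $f(x)=0$ otherwise.
By \eqref{Imm} and the uniform continuity of $\Sigma$, the functions $f$ are uniformly bounded and tend to $\frac12$ locally uniformly.
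Since $\re\widetilde m(i)=0$, we have
\[ \widetilde m(\zeta)=\zeta+o(1)+\frac1\pi\int f(x)\Big(\frac{1}{x-\zeta}-\frac{x}{1+x^2}\Big)dx, \]
where $o(1)$ is uniform for bounded $\zeta$.
The last term equals $i/2$ if $f$ is replaced by $\frac12$.
The contribution of $f-\frac12$ from $|x|>R$ is $\cO(1/R)$ for bounded $\zeta$ and large $R$.
The contribution from $|x|\le R$ tends to zero locally uniformly in $\im\zeta>0$.
It also tends to zero in $L^2_{\mathrm{loc}}(\R)$, since the Hilbert transform is bounded on $L^2$.
\end{proof}

\subsection{Proofs}
\begin{proof}[Proof of Theorem~\ref{T1}]
By \eqref{mG} and \eqref{Imm}, $G$ is continuous up to $I$.
On the interior of $I$, the spectral measure of $ge_0$ for $K$ therefore has the density $\pi^{-1}\im m/|m|^2$.
In the variable $x=(\lambda-\lambda_\omega)/\Gamma$, this density becomes $\pi^{-1}\im\widetilde m/|\widetilde m|^2$.
By Proposition~\ref{PL}, it is locally uniformly bounded and converges in $L^1_{\mathrm{loc}}$ to the Cauchy density
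\[ \frac{1}{2\pi(x^2+1/4)}. \]
By Lemma~\ref{LQ}(2), the spectral measures of $ge_0$ and $\psi e_0$ differ on $I$ by $\cO(\omega)$ in total variation.
The spectral measure of $\psi e_0$ and the Cauchy distribution are both probability measures.
Thus the former, in the variable $x$, converges to the latter in total variation on all of $\R$.
Taking Fourier transforms, we obtain
\[ \langle\psi e_0,e^{-itK}\psi e_0\rangle=e^{-i\lambda_\omega t-\Gamma t/2}+o(1) \]
uniformly in $t\ge0$.

The left side is the mean of $\langle\psi,U(t_0+t,t_0)\psi\rangle$ over $0\le t_0\le T$. We write
\[ U(t_0+t,t_0)=U(t,t_0+t)^*U(t,0)U(0,t_0). \]
By Lemma~\ref{LQ}(1), both $U(0,t_0)\psi$ and $U(t,t_0+t)\psi$ are equal to $e^{iE_0t_0}\psi+\cO(\omega)$.
Hence the mean equals $\langle\psi,U(t,0)\psi\rangle+\cO(\omega)$, uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The point $\lambda_\omega$ has distance at least $c\omega$ from the thresholds.
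By Lemma~\ref{LB}(2) and Cauchy's estimate, $M(z)$ is holomorphic and $\|M'(z)\|\le C\omega^{-4}$ for $|z-\lambda_\omega|\le\omega^2/2$.
We apply Proposition~\ref{PR} with $\theta=1/10$.
A Neumann series shows that $QM(z)Q$ is invertible in the disc $|z-\lambda_\omega|<e^{-S_0/(5\omega)}$, with inverse $\cO(\omega^{-1}e^{S_0/(10\omega)})$.
Thus \eqref{Schur} continues $m$ holomorphically to this disc, and $|m|\le e^{S_0/(5\omega)}$ there.

By Cauchy's estimate,
\[ \widetilde m''(\zeta)=\cO(\Gamma e^{3S_0/(5\omega)})=o(1) \]
for bounded $\zeta\in\mathbb{C}$.
The convergence $\widetilde m\to\zeta+i/2$ in Proposition~\ref{PL} therefore holds locally uniformly on $\mathbb{C}$.
By Hurwitz's theorem, $\widetilde m$ has a zero at $-i/2+o(1)$.
The corresponding zero $z_\omega$ of $m$ is a pole of $M(z)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Since $N=0$, we may take $\delta=\frac12$. Then $I$ has length $\omega$.
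By \eqref{Imm}, $m$ has no zero on $I$, so $M(\lambda)$ is invertible for $\lambda\in I$.
The operators $M(z+\omega)$ and $M(z)$ are unitarily equivalent.
By continuity and \eqref{Minv}, $v(K-z)^{-1}v$ is therefore bounded uniformly on $\im z>0$, for each fixed small $\omega$.
The same holds for $v(K_0-z)^{-1}v$.
Thus $v$ is both $K$-smooth and $K_0$-smooth, and $K-K_0=vJv$.
By Kato's theorem on smooth perturbations (see \cite[section XIII.7]{RS}), the wave operators for $K$ and $K_0$ exist and are unitary.
The spectrum of $K_0$ is purely absolutely continuous by \eqref{KH}, so the same is true for $K$.
Finally, if $U(T,0)f=e^{-i\lambda T}f$ with $f\ne0$, then $e^{i\lambda t}U(t,0)f$ would be an eigenvector of $K$.
\end{proof}

\end{document}
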